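\documentclass{amsart}
\usepackage{amssymb}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\mni{\medskip\noindent}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Locally nilpotent derivations in dimension three]
{Local slice constructions give all locally nilpotent derivations in dimension three}
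\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kernel of every nonzero locally nilpotent derivation of $\C[x,y,z]$ is obtained from that of a partial derivative, in some coordinate system, by finitely many local slice constructions. This answers a question of Freudenburg. We also show that the plinth ideal of an irreducible locally nilpotent derivation is generated by $P(f)$ or by $P(f)g$, for suitable generators $f,g$ of its kernel.
\end{abstract}

\maketitle

\section{Introduction}

Let $B=\C[x,y,z]$. A derivation $D$ of $B$ is {\it locally nilpotent} if each element of $B$ is killed by some power of $D$. The groups $\exp(tD)_{t\in\C}$ are exactly the algebraic $G_a$-actions on affine three-space, and they are the main known source of automorphisms of $B$.

\medskip In two variables every such derivation is a multiple of a partial derivative in a suitable coordinate system \cite{Ren}. In three variables, Bass \cite{Bass} found one that is not triangulable. Daigle gave a criterion for triangulability \cite{Dai96}, and Barkatou, El Houari and El Kahoui gave an algorithm \cite{BEE} based on the {\it plinth ideal} $\ker D\cap D(B)$. These works concern derivations of rank at most two, that is, those which kill a coordinate. Such derivations are described in \cite{DF}. The irreducible ones are characterized by having a plinth ideal generated by a polynomial in one coordinate of the kernel \cite[Theorem 3.1]{BEE}.

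\medskip Derivations of rank three were discovered by Freudenburg \cite{Fre98}. To explain them he introduced the {\it local slice construction}, an explicit operation that turns one locally nilpotent derivation into another \cite{Fre97}. He asked whether all irreducible locally nilpotent derivations of $B$ arise from partial derivatives by repeating it; see also \cite{Dai04,Fre17}. Daigle obtained a positive answer for derivations that are homogeneous with respect to positive weights, see \cite{Dai04,Dai07}. That case rests on the classification of affine rulings of weighted projective planes \cite{DR}. Without homogeneity, families of rank three examples are known \cite{DG}, but we know of no general description.

\medskip We prove two results, with no assumption on the rank or on a grading. The plinth ideal of an irreducible locally nilpotent derivation is generated by $P(f)$ or by $P(f)g$, where $f,g$ are suitable generators of the kernel (Theorem \ref{plinth}). Every kernel is reached by finitely many local slice constructions from $\C[x',y']$, for some coordinate system $x',y',z'$ (Theorem \ref{main}). This gives a recursive description of all $G_a$-actions on $\C^3$ up to conjugation. We do not decide the stronger question of whether $x',y',z'$ can be prescribed in advance, which is the connectedness of Freudenburg's graph of kernels.

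\medskip The proof is a descent on degree functions, in the spirit of the Sarkisov program and of the space of valuations of Lamy and Przytycki \cite{LP}. Passing to the leading part of a derivation is Makar-Limanov's method \cite{ML}, and our analysis of that leading part is modelled on \cite{FZ}. Kaliman \cite{Kal04} used the vanishing of the third homology group to control the quotient morphism of an action, and we use it in a similar way at infinity. The descent step relies on Shokurov's theory of complements \cite{Pro,PS}.

\medskip Section \ref{sec:basics} collects known facts. Section \ref{sec:lift} gives a criterion for a homogeneous element to be a leading form, and Section \ref{sec:plinth} applies it to the plinth ideal. Section \ref{sec:charts} studies the case of plinth ideal $(fg)$. Section \ref{sec:descent} provides the descent step, and Section \ref{sec:main} proves the main theorem. We end with two examples.

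\section{Notation and basic facts}\label{sec:basics}

We write $X=\Spec B$ and $\omega=dx\wedge dy\wedge dz$. Whenever a polynomial $f$ has been singled out, $K$ denotes $\C(f)$ and a subscript $K$ denotes localization at $\C[f]\setminus0$.

\subsection{Kernels and plinth ideals}
By a {\it kernel} we mean the kernel $A$ of a nonzero locally nilpotent derivation of $B$. It is factorially closed, so its prime elements are prime in $B$. A {\it local slice} is an element whose derivative lies in $A\setminus 0$. We refer to \cite{Fre17} for the elementary theory.

\begin{theorem}\label{known}Let $A$ be a kernel.

i) $A=\C[f,g]$ for some $f,g$ \cite{Miy85}. The derivation $D_A=\jac(f,g,\cdot)$ is locally nilpotent and irreducible, and every locally nilpotent derivation with kernel $A$ belongs to $AD_A$ \cite{Dai97}.

ii) The plinth ideal $A\cap D_A(B)$ is principal \cite{DK}.

iii) Each irreducible component of its zero set in $\Spec A$ has normalization $\AA^1$ \cite[Theorem 5.4]{Kal04}.

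iv) If it meets $\C[f]\setminus0$, then $f$ is a coordinate of $B$ \cite{Kal02}, \cite[Theorem 3.1]{BEE}.
\end{theorem}

We call a generator of this ideal a {\it plinth generator} of $A$. We also need the following consequence of Rentschler's theorem, applied to a multiple of $\partial_\xi$.

\begin{lemma}\label{rent}Let $A$ be a polynomial ring in two variables and $K_1$ a subfield of $\Frac A$ with $K_1=\Frac(A\cap K_1)$. If the ring $K_1A$ is a polynomial ring $K_1[\xi]$, then $A\cap K_1=\C[f]$ for a coordinate $f$ of $A$.
\end{lemma}

\subsection{Local slice constructions}
Let $A=\C[f,g]$ be a kernel and let $s\in B\setminus gB$ satisfy $D_As=P(f)g\ne0$. There is an irreducible polynomial $\varphi$ and an element $g'\in B$ with
$$gg'=\varphi(f,s).$$
By \cite{Fre97}, $\jac(f,g',\cdot)$ is locally nilpotent. Its kernel $A'=B\cap K[g']$ is said to be obtained from $A$ by a {\it local slice construction}.

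\subsection{Degree functions}
Suppose $y_1,y_2,y_3$ generate the field $\Frac B$. Giving them real weights defines a {\it monomial degree function} $w$, and $-w$ is a valuation. We write $\bar r$ for the leading form of $r$, and $\gr_wB$ for the graded ring spanned by the leading forms of elements of $B$. Derivations and $3$-forms also have leading parts. They are computed in the bases $y_i\partial_{y_i}$ and $\dlog y_1\wedge\dlog y_2\wedge\dlog y_3$, and do not depend on the system $y_i$ in which $w$ is monomial. The leading part $\bar E$ of a nonzero locally nilpotent derivation $E$ of $B$ is a nonzero locally nilpotent derivation of $\gr_wB$.

For a divisorial valuation $v=q\ord_\Gamma$ and a top form $\Omega$, put $v(\Omega)=q(1+\ord_\Gamma\Omega)$. For $w=-v$ put $w(\Omega)=-v(\Omega)$. A toric pair is log canonical and its log canonical places are toric. Hence
\begin{equation}\label{toric}
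v(\dlog y_1\wedge\dlog y_2\wedge\dlog y_3)\ge0,
\end{equation}
with equality if and only if $v$ is monomial in $y_1,y_2,y_3$.

\begin{lemma}\label{cyl}Let $w$ be a monomial degree function with value group $\Z$, nonnegative on $B\setminus0$, and let $R=\gr_wB$. Let $E\ne0$ be a locally nilpotent derivation that kills an element of positive degree. Let $R'$ be the localization of $R$ at the nonzero homogeneous elements of $\ker\bar E$. Then
$$R'=K_1[\theta^{\pm1}][\rho],\qquad R'_0=K_1[\xi],\qquad \xi=\rho^m\theta^{-j},$$
where $K_1$ is a field of transcendence degree one, $\theta,\rho$ are homogeneous, and $K_1[\theta^{\pm1}]$ is the kernel of $\bar E$ in $R'$. The form $\bar\omega$ has no zero or pole along a homogeneous height one prime of $R'$. The valuation $v_E=-\deg_\rho$ satisfies $v_E(\bar\omega)=-1$.
\end{lemma}
\begin{proof}The localized kernel is a graded ring whose nonzero homogeneous elements are units, and it is not concentrated in degree zero. So it is $K_1[\theta^{\pm1}]$. The derivation $\bar E$ has a homogeneous slice $\rho$ in $R'$, which gives the description of $R'$ and $R'_0$. The flow of $E$ preserves $\omega$. Taking leading parts in the equation $L_E\omega=0$ gives $L_{\bar E}\bar\omega=0$. Thus $\bar\omega$ is a unit of $R'$ times $d\zeta\wedge d\theta\wedge d\rho$, where $\zeta\in K_1\setminus\C$.
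\end{proof}

Let $S$ be a normal $\Q$-factorial surface, projective over an affine variety, and let $H$ be a relatively ample $\Q$-divisor. Put
$$R(S,H)=\bigoplus_{n\ge0}H^0(S,\lfloor nH\rfloor)\tau^n,$$
see \cite{Dem}. A prime divisor $\Gamma$ over $S$ defines a homogeneous valuation by $v_\Gamma(a\tau^n)=\ord_\Gamma a+n\ord_\Gamma H$. For a rational $2$-form $\eta$ on $S$,
\begin{equation}\label{vgamma}
v_\Gamma(\tau^n\eta\wedge\dlog\tau)=1+\ord_\Gamma\eta+n\ord_\Gamma H.
\end{equation}
If $\Gamma\subset S$, let $m_\Gamma$ be the denominator of $\ord_\Gamma H$. The $m_\Gamma v_\Gamma$ are the normalized valuations of the relevant homogeneous height one primes of $R(S,H)$.

\subsection{Birational geometry}
We use the terminology of \cite{KM}, the relative Kawamata--Viehweg vanishing theorem, and the following results.

\begin{theorem}\label{bir}
i) \cite[Lemma 3.3]{Bir} Let $Y\to T$ be a projective surjection of smooth varieties with connected fibres, and let $G$ be a $\Q$-divisor with vertical negative part $G^-$. Suppose that each prime divisor of $T$ is the image of a prime divisor not in $G^-$, and that $G$ is numerically trivial over $T$ on each component of $G^-$. Then $G\ge0$.

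ii) \cite[\S3]{PS} Let $(S,\Delta)$ be a klt surface pair, and let $\Delta^0\ge0$ be such that $(S,\Delta+\Delta^0)$ is lc but not plt. There is a blow-up $S'\to S$ with a single exceptional curve $\Gamma$, which is an lc place of $(S,\Delta+\Delta^0)$, such that $(S',\Gamma+\Delta)$ is plt. Such plt blow-ups pull back under finite crepant covers \cite[\S2]{LX}. Over a smooth point without boundary they are weighted blow-ups \cite[Chapter 6]{Pro}.

iii) Let $S'$ be a $\Q$-factorial projective surface, $\Gamma\simeq\PP^1$ a curve, and $\Delta$ a boundary with coefficients $1-1/m$. Suppose that $(S',\Gamma+\Delta)$ is plt near $\Gamma$ and that $-(K_{S'}+\Gamma+\Delta)$ is nef and big. Then the pair is plt, by the connectedness theorem. If the different on $\Gamma$ is supported in two distinct points $q_1,q_2$, there is a reduced divisor $\Delta^+\ge\Gamma+\lceil\Delta\rceil$ such that $(S',\Delta^+)$ is lc, $K_{S'}+\Delta^+\sim0$, and the new different on $\Gamma$ is $q_1+q_2$ \cite[Proposition 4.4.1]{Pro}.
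\end{theorem}

\section{Lifting leading forms}\label{sec:lift}

We first bound the denominators that occur when elements of $B$ are written as polynomials in a local slice.

\begin{lemma}\label{local}Let $A$ be a kernel and $p$ a prime of multiplicity $\mu\ge1$ in its plinth generator. Let $s$ be a local slice with $\ord_p(D_As)=\mu$. The class of $s$ in $B/pB$ is algebraic over $\Frac(A/pA)$, of degree $d\ge2$. If an element of $B\subset\Frac(A)[s]$ has top term $as^n$, then $\ord_pa\ge-n\mu/d$.
\end{lemma}
\begin{proof}Since $D_A$ is irreducible, it induces a nonzero derivation of $B/pB$. This derivation kills $s$, so $s$ is algebraic. If $d=1$, some $(s-a)/p$ with $a\in A_{(p)}$ lies in $B_{(p)}$, contrary to the definition of $\mu$.

Let $O$ be the strict henselization of $A_{(p)}$. The geometric fibre over $p$ is reduced. By Hensel's lemma there are $O$-points of $X$ at which $s$ takes values $s_1,\dots,s_d$ with distinct residues. The $G_a$-action moves them to points where $s=s_i+p^\mu t$, for any $t\in O$. Evaluate $a\prod_k(s-z_k)\in B$ at such a point, with $t$ general. We get
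$$\ord_pa+\sum_k\min(\ord_p(s_i-z_k),\mu)\ge0.$$
For each $k$, at most one $i$ gives a positive term. Summing over $i$ yields $d\ord_pa+n\mu\ge0$.
\end{proof}

\begin{definition}An {\it edge} is a triple $(f,g,s)$ in $B$ such that $A=\C[f,g]$ is a kernel, $D_As=P(f)g\ne0$, and $g$ divides the plinth generator of $A$.
\end{definition}

An edge defines a local slice construction $gg'=\varphi(f,s)$ with $d=\deg_s\varphi\ge2$. By Lemma \ref{local} and induction on the degree in $s$, we have $B_K=K[g,s,g']$. The monomials $g^js^m$ and $g'^js^m$ form a $K$-basis of this ring.

\begin{lemma}\label{reverse}After $g'$ is divided by a polynomial in $f$, we have $A'=\C[f,g']$, and $(f,g',s)$ is an edge with $\jac(f,g',s)=-P(f)g'$.
\end{lemma}
\begin{proof}The formula follows from $\omega=df\wedge\dlog g\wedge ds/P(f)$. By Lemma \ref{rent}, $A'=\C[f,g_0]$, and we may assume that $g'=a_1(f)g_0+a_0(f)$ is prime. Modulo $g'$ the element $s$ is algebraic of degree $d\ge2$ over $K$. So the generic fibre over the curve $g'=0$ is not a line, and $g'$ divides the plinth generator of $A'$. By Theorem \ref{known} $iii)$, $a_1$ is constant.
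\end{proof}

The {\it points} of the edge are the degree functions $w_\beta$, $0\le\beta\le d$, that give $f,g,s$ the weights $0,\beta,1$. They are nonnegative on $B\setminus0$, and $w_\beta(g')=d-\beta$, $w_\beta(\omega)=1$. The two ends are the degree functions $\deg_{D_A}$ and $\deg_{D_{A'}}$. At an interior point the elements of degree zero form $\C[f]$, and
\begin{equation}\label{cox}
(\gr_{w_\beta}B)_K=K[Y_1^d,Y_1Y_2,Y_2^d],\qquad \bar g=Y_1^d,\quad\bar s=Y_1Y_2.
\end{equation}

We do not know in advance that the rings $\gr_wB$ are finitely generated. The next result replaces this in two situations:

\mni (a) $w=\deg_{D_A}$ for a kernel $A$, and $T=\Spec A$;

\noindent (b) $w$ is a rational interior point of an edge, scaled to have value group $\Z$, there is $E$ as in Lemma \ref{cyl} with $\bar E(f)\ne0$, and $T=\Spec\C[f]$.

\begin{theorem}\label{lift}In both cases $R=\gr_wB$ is a graded subring of a ring $R^\natural=R(S,H)$ with the same fraction field. Here $S=T$ in case (a), and $S\to T$ is a $\PP^1$-fibration with irreducible fibres in case (b). Moreover:

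i) $R$ contains every homogeneous $r\in R^\natural$ such that $v_\Gamma(r\bar\omega)>0$ for all prime divisors $\Gamma$ over $S$;

ii) $R$ contains a nonzero homogeneous ideal of $R^\natural$. Consequently the ring $R'$ of Lemma \ref{cyl} is a localization of $R^\natural$.
\end{theorem}
\begin{proof}{\it Step 1.} Extend $X\to T$ to a projective morphism $\pi:\tilde X\to T$, with $\tilde X$ smooth. We take the boundary $\partial=V+\sum V_i$ to have simple normal crossings, with $w=-\ord_V$. For all but finitely many $t\in T$ we have $H^1(\partial_t)=0$. Indeed, in case (a) $\partial_t$ lies in a tree of rational curves. In case (b) it is the boundary of a smooth surface $gg'=\varphi(t,s)$, which is such a tree.

Let $\sigma$ be a section of $R^2\pi_*\Q_\partial$ with finite support. We claim that there is a $\Q$-divisor $M$, supported on the vertical $V_i$, whose class restricts to $\sigma_t$ on every $\partial_t$. The groups $H^2_c(T,R^1\pi_*\Q_\partial)$ and $H^3_c(T,\pi_*\Q_\partial)$ vanish. By the Leray spectral sequence, $\sigma$ comes from $H^2_c(\partial)$. Since $H^3_c(X)=0$, it comes from $H^2_c(\tilde X)$. Since $H^2(X)=0$, the resulting class in $H^2(\tilde X)$ is that of a divisor $M$ supported on $\partial$. Having compact support, the class vanishes on a general fibre of $\pi$. The boundary components of that fibre are numerically independent, because its affine part has only constant units. So $M$ is vertical.

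\mni {\it Step 2.} We construct a divisor $L=V+\sum c_iV_i$.

In case (a), consider the $V_i$ that map onto a given curve of $T$. Over its generic point they form a proper part of a fibre, so their intersection matrix is negative definite. We can therefore choose $L_0=V+\sum c_i^0V_i$ whose class defines a section $\sigma$ with finite support. Then $L=L_0-M$ has degree zero on every complete curve in $\partial$.

In case (b), let $\cR=\bigoplus_n\{r\in B: w(r)\le n\}\varpi^n$, so that $\cR/\varpi\cR=R$. Choose $Q(f)\neq 0$ such that $B[1/Q]=\C[f,1/Q][g,s,g']$ and the top coefficient of $\varphi$ is invertible there. Then $\cR[1/Q]$ is finitely generated. Since $f\in K_1[\xi]\setminus K_1$, for each root $a$ of $Q$ some homogeneous height one prime of $R'$ contains $f-a$. This gives a local ring $O_a$ of $\cR$ such that $O_a/\varpi$ is a discrete valuation ring. Its residue field is finitely generated of transcendence degree two. The completion of $O_a$ is regular of dimension two.

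Take a normal finitely generated graded subalgebra $\cR_1\subset\cR$ that contains $f,\varpi$ and agrees with $\cR$ after inverting $Q$, and also after inverting $\varpi$. Take it large enough to generate the maximal ideal and the residue field of each $O_a$. The corresponding local ring of $\cR_1$ has dimension two. Its completion is a domain and surjects onto that of $O_a$, so the two completions are equal. Thus the $\Q$-Cartier boundary $\partial^\circ=\{\varpi=0\}$ of $\Proj\cR_1$ contains a curve $C_a$ over $a$, at whose generic point $\partial^\circ$ coincides with $V$. If $Q(a)\ne0$, let $C_a$ be the whole fibre $\partial^\circ_a$, which is irreducible. We may assume that $\tilde X$ dominates $\Proj\cR_1$. Let $L_0$ be the pull-back of $\partial^\circ$.

For a root $a$ of $Q$, cut $\partial^\circ$ by a local equation transversal to $C_a$ at a general point. This defines a Cartier divisor on $\partial^\circ$ over a small disc around $a$. It has degree one on $C_a$, degree zero on the other curves over $a$, and positive degree on the nearby fibres. Subtracting a positive multiple of its class from the class of $\partial^\circ$ gives a section of $R^2\pi_*\Q_{\partial^\circ}$ supported at $a$. Let $\sigma$ be the pull-back to $\partial$ of the sum of these sections, and put $L=L_0-M$. Then $L$ has nonnegative degree on the complete curves in $\partial$, and degree zero on those that do not map onto some $C_a$. It has the same coefficients as $L_0$ on the horizontal components. By negative definiteness, the same holds on the components that map onto some $C_a$.

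\mni {\it Step 3.} Let $r\in B\setminus 0$ and $n\ge w(r)$. In both cases the negative part of $\dv r+nL$ consists of vertical boundary components on which $L$ is numerically trivial over $T$. Every prime divisor of $T$ is dominated by one of $X$. By Theorem \ref{bir} $i)$,
\begin{equation}\label{effective}
\dv r+nL\ge0.
\end{equation}
Taking $r=1$ shows that $L$ is effective, hence nef over $T$. It is big on the generic fibre.

Choose $\tau\in\Frac B$ with $w(\tau)=1$, and use the same letter for its leading form. Let $S=T$ in case (a). In case (b), obtain $S$ from the ruled surface $V$ by contracting all fibre components other than the $C_a$. This surface has rational singularities, so it is $\Q$-factorial. By Step 2, $(L+\dv\tau)|_V$ is the pull-back of a relatively ample $\Q$-divisor $H$ on $S$. By (\ref{effective}), $R\subset R(S,H)$.

\mni {\it Step 4.} For $n\ge1$, vanishing gives $H^1(\tilde X,K_{\tilde X}+\lceil nL\rceil)=0$. So the residue map
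$$H^0(\tilde X,K_{\tilde X}+V+\lceil nL\rceil)\longrightarrow H^0(V,K_V+\lceil nL\rceil|_V)$$
is onto. The elements of the source are multiples of $\omega$ by elements of $B$. By (\ref{vgamma}), the target consists of the homogeneous forms $r\bar\omega$ of degree $n$ with $v_\Gamma(r\bar\omega)>0$ for all curves $\Gamma\subset V$. This proves $i)$.

The elements $r\in R^\natural$ that satisfy these inequalities span an ideal. It is nonzero, since $v_\Gamma(\bar\omega)>0$ for all but finitely many $\Gamma\subset V$. Finally $R'$ is Noetherian and normal and contains this ideal, so it contains $R^\natural$.
\end{proof}

\section{Structure of the plinth ideal}\label{sec:plinth}

For positive integers $d,e$ put
$$\Sigma=\Sigma_{d,e}=\{(i,j,m)\in\Z^3:\ m+ei\ge0,\ m+dj\ge0,\ m\ge0\}.$$

\begin{theorem}\label{plinth}Let $A$ be a kernel, $h$ its plinth generator, and $s\in B$ such that $D_As=h$.

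i) There are generators $f,g$ of $A$ such that $h=P(f)$ or $h=P(f)g$.

ii) Given a coordinate $\ell\notin A$ of $B$, they can be chosen so that, in the second case, the top term of $\ell$ in $s$ is $a(f)(s^d/g)^k$ with $a\in K$ and $d,k\ge1$.

iii) Suppose $h=fg$, and let $d,e$ be the degrees of $s$ modulo $g$ and $f$ given by Lemma \ref{local}. Then the top terms in $s$ of the elements of $B$ span $\C[\Sigma]=\bigoplus_{(i,j,m)\in\Sigma}\C f^ig^js^m$.
\end{theorem}
\begin{proof}Apply Theorem \ref{lift} to $w=\deg_{D_A}$, with $\tau=s/h$. Then $R\subset A[\tau]$, and $\bar\omega$ is the product of $d\tau$ and the volume form of $A$. Write $H=-\sum\alpha_p\dv p$, so that $v_p(\bar\omega)=1-\alpha_p$. Let $\mu_p=\ord_ph$, and let $d_p$ be the degree from Lemma \ref{local}. By Theorem \ref{lift} $ii)$, $\alpha_p$ is the infimum of $\ord_p(a)/n$ over all $a\tau^n\in R$ with $n\geq1$. So $\alpha_p=0$ if $\mu_p=0$. Otherwise Lemma \ref{local} gives
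\begin{equation}\label{alpha}
\alpha_p\ge\mu_p(1-1/d_p)\ge\mu_p/2.
\end{equation}
If $\mu_p=1$ then $\alpha_p=1-1/d_p$, as one sees by dividing the minimal polynomial of $s$ by $p$.

Let $E$ be a partial derivative that kills $\ell$, and use the notation of Lemma \ref{cyl}. The ring $R^\natural$ is free over $A$, and $R'$ is a localization of it. By going down, every maximal ideal of $K_1[\xi]$ contracts to a height one prime of $A$. Hence coprime elements of $A$ remain coprime in $K_1[\xi]$. It follows that an element of $K_1[\xi]$, written as a reduced fraction over $A$, has its denominator in $K_1$. Lemma \ref{rent} now gives a coordinate $f$ of $A$ with $K_1=K$ and $A_K=K[\xi]$.

Let $p\notin\C[f]$ be a prime of $A$. The valuation $m_pv_p$ belongs to a homogeneous prime of $R'$, so Lemma \ref{cyl} gives $m_p(1-\alpha_p)=1$. In particular $\alpha_p<1$, and (\ref{alpha}) forces $\mu_p\le1$. If $\mu_p=1$ then $m_p=d_p\ge2$, so $p$ has a multiple factor in $R'$. The only prime of $K[\xi]$ that can have one is $\xi$. Thus either $h\in\C[f]$, or $h=P(f)g$ with $g$ a prime of degree one in $\xi$. In the latter case write $A=\C[f,g_0]$ and $g=a_1(f)g_0+a_0(f)$. By Theorem \ref{known} $iii)$, $a_1$ is constant. This proves $i)$.

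Since $\bar\ell$ is a unit of $R'$, we have $v_p(\bar\ell)=0$ for all $p\notin\C[f]$. This is $ii)$.

If $h=fg$ then $R^\natural=\C[\Sigma]$. Moreover $v_\Gamma(\bar\omega)$ is the log discrepancy of $\Gamma$ for the klt pair $(\AA^2,(1-1/e)\dv f+(1-1/d)\dv g)$. So $R=R^\natural$ by Theorem \ref{lift} $i)$.
\end{proof}

\begin{corollary}Every nontrivial $G_a$-action on $\C^3$ has an invariant $f$ whose generic fibre is a plane or a Danielewski surface $gg'=\varphi(s)$ over $\C(f)$.
\end{corollary}

\section{Derivations with plinth ideal $(fg)$}\label{sec:charts}

In this section and the next, $\cC$ is a set of kernels with two properties: it contains both ends of an edge whenever it contains one, and none of its members contains a coordinate of $B$. Our goal is to show that $\cC$ is empty.

A {\it chart} is a triple $(f,g,s)$ in $B$ with $\C[f,g]\in\cC$ and $\jac(f,g,s)\in\C^*fg$. By Theorem \ref{known} $iv)$, $fg$ is then a plinth generator. So a chart gives two edges, with relations
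$$gg'=\varphi(f,s),\qquad ff'=\psi(g,s).$$
Put $d=\deg_s\varphi\ge2$, $e=\deg_s\psi\ge2$, $b=\deg_f\varphi$ and $c=\deg_g\psi$.

By Theorem \ref{plinth} $iii)$, some $u\in B$ has top term $s^{de}/(f^dg^e)$, and $B$ is finite over $\C[f,g,u]$. Modulo $g$, the elements $f,u$ are algebraically independent, while $s$ is integral over $\C[f,u]$ and algebraic over $\C(f)$. So we may take $\varphi$ monic in $s$, and likewise $\psi$. It follows that
\begin{equation}\label{locchart}
B[1/f]=\C[f^{\pm1},g,s,g'],\qquad B[1/g]=\C[f,g^{\pm1},s,f'].
\end{equation}
Since $s$ is not constant on any surface $f=a$, no $f-a$ divides $g'$. By Lemma \ref{reverse}, $(f,g',s)$ is again a chart. Starting from $f_0=f$, $f_1=g$, we obtain charts $(f_k,f_{k+1},s)$ for $k\in\Z$, with
$$f_{k-1}f_{k+1}=\varphi_k(f_k,s),\qquad d_k=\deg_s\varphi_k\ge2,\qquad b_k=\deg_{f_k}\varphi_k.$$
These relations are analogous to those of a rank two cluster algebra.

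For $\chi=(i,j,m)\in\Sigma$ we choose $u_\chi\in B$ with top term $f^ig^js^m$ as follows. If $i\ge0$ or $j\ge0$, we take the appropriate monomial in $f,g,s$, in $f,g',s$, or in $f',g,s$. If $i,j<0$, we take an element whose Laurent expansion contains no other exponent from $\Sigma$. It exists by successive subtraction. The $u_\chi$ form a basis of $B$, and we take $u=u_{(-d,-e,de)}$.

\begin{lemma}\label{basis}Give $f,g,s$ weights $\alpha,\beta,1$ such that $\bar\varphi=s^d$ and $\bar\psi=s^e$. Then $\bar u_\chi=f^ig^js^m$ for all $\chi$, and $\gr B=\C[\Sigma]$.
\end{lemma}
\begin{proof}The condition on the weights is open, so it suffices to treat generic weights. By (\ref{locchart}), the coefficient of $f^{-k}$ in an element of $B$ is divisible by $\psi^k$, and that of $g^{-k}$ by $\varphi^k$. Hence every leading monomial has its exponent in $\Sigma$. The lemma follows from the choice of $u_\chi$.
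\end{proof}

Put $\chi^\sharp=(m+ei,m+dj,m)\in\N^3$. The weight of $\chi$ is then
\begin{equation}\label{bary}
w(\chi)=\langle\chi^\sharp,\sigma\rangle,\qquad
\sigma=(\sigma_1,\sigma_2,\sigma_3)=\Big(\frac\alpha e,\ \frac\beta d,\ 1-\frac\alpha e-\frac\beta d\Big).
\end{equation}

\begin{lemma}\label{coprime}We have $\gcd(d,e)=1$, and each of the curves $\varphi=0$, $\psi=0$ has one place at infinity.
\end{lemma}
\begin{proof}Let $\gamma=\gcd(d,e)$, and take small rational weights $\alpha,\beta>0$. The Rees algebra defines a flat family over a line, with a contracting $\C^*$-action. Its nonzero fibres are $X$, and its zero fibre is $Z=\Spec\C[\Sigma]$. The map $\chi\mapsto\chi^\sharp$ presents $Z$ as the quotient of $\C^3$ by a diagonal group of order $de$ without reflections. So $Z$ is smooth outside the images of the three axes. Along the punctured axes it is the product of $\C^*$ with a singularity of type $A_{d-1}$, $A_{e-1}$ and $A_{\gamma-1}$ respectively. By Poincar\'e duality on the complement of the axes, $H^5_c(Z,\Z)$ has order $de$.

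Let $\Psi$ and $\Phi$ be the integral nearby and vanishing cycle complexes on $Z$, see \cite{Dim}. By homogeneity, $H^*(Z,\Psi)$ is the cohomology of the Milnor fibre at the vertex, and this fibre is homotopy equivalent to $X$. Since $X$ is smooth, $\Psi[3]$ is self-dual. Hence $H^4_c(Z,\Psi)=0$, and $H^4_c(Z,\Phi)$ embeds in $H^5_c(Z,\Z)$.

The complex $\Phi$ vanishes outside the punctured axes. On each of them it is a local system in degree two, whose stalk is $H^2$ of the Milnor fibre of the transversal singularity. So $H^4_c(Z,\Phi)$ is the sum of three groups of monodromy coinvariants. Restriction to the link of the singularity, on which the monodromy is trivial, maps these groups onto $\Z/d$, $\Z/e$ and $\Z/\gamma$. Therefore $\gamma=1$ and the three groups are finite.

Along the axis where $f\ne0$, the transversal Milnor fibre is the surface $gg'=\varphi(f,s)$ with $|f|$ large. Its rational $H^2$ is the reduced permutation representation on the roots of $\varphi$. As the coinvariants are finite, the monodromy around $f=\infty$ is transitive on the roots. The same applies to $\psi$.
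\end{proof}

It follows that, for the weights $d/b$ and $1$ of $f$ and $s$, the leading form of $\varphi$ is a power of an irreducible binomial and contains $s^d$ and $f^b$. On the curve $\psi=0$, the functions $g$, $s$ and $g'=\varphi(0,s)/g$ have poles of orders $e$, $c$ and $cd-e$ at infinity. The curve $\varphi_{-1}(g',s)=0$ has the same function field. Hence
\begin{equation}\label{rec}
b_{k-1}=b_{k+1},\qquad d_{k-1}+d_{k+1}=b_{k+1}d_k.
\end{equation}

Call a chart of the sequence {\it lowest} if $d+e$ is minimal. In a lowest chart $2d\le be$ and $2e\le cd$. So $bc\ge4$, and equality would contradict $\gcd(d,e)=1$. Thus $bc\ge5$. The numbers $d/(be)$ and $e/(cd)$ are at most $1/2$ and their product is at most $1/5$, so
\begin{equation}\label{tenth}
1-\frac d{be}-\frac e{cd}\ge\frac1{10}\qquad\text{in a lowest chart.}
\end{equation}
The left side is positive in every chart, because (\ref{rec}) preserves $bcde-cd^2-be^2$. Also $d_{k-2}+d_{k+2}=(bc-2)d_k$, so $d_k\to\infty$ as $|k|\to\infty$.

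A degree function $w$ with $w(s)=1$ that is monomial in one chart of the sequence is monomial in all of them. The numbers $\alpha_k=w(f_k)$ satisfy
\begin{equation}\label{trop}
\alpha_{k-1}+\alpha_{k+1}=\max(d_k,b_k\alpha_k).
\end{equation}
The {\it centre} $w^*$ is given by $\alpha^*_k=d_k/b_k$. The {\it polygon} $\Pi$ of the chart is the union over $k$ of the rectangles
$$0\le\alpha_k\le\alpha_k^*,\qquad0\le\alpha_{k+1}\le\alpha_{k+1}^*.$$
On the rectangle of $(f,g,s)$ we have $\sigma_3>0$. By Lemma \ref{basis} and continuity,
\begin{equation}\label{max}
w\Big(\sum\lambda_\chi u_\chi\Big)=\max\{w(\chi):\lambda_\chi\ne0\}
\end{equation}
on this rectangle. Its points with $\alpha\beta=0$ lie on edges. Its other points are {\it positive}, meaning positive on $B\setminus\C$.

\begin{lemma}\label{attain}Let $\ell\in B\setminus0$. Consider the degree functions $w$ that are monomial in a given chart, nonnegative on $B\setminus0$, and have $w(s)=1$. Then $w(\ell)$ attains its minimum over this set at a rational point of $\Pi$.
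\end{lemma}
\begin{proof}Suppose $w(\ell)<w^*(\ell)$, and put $\delta_k=\alpha_k-\alpha_k^*$. It suffices to show that $w$ lies in one of finitely many rectangles.

If some $\delta_k\le0$, then $\delta_{k-1}+\delta_{k+1}=0$, so $w$ lies in a rectangle. In its chart, take $\chi=(i,j,m)$ occurring in $\ell$ with $w^*(\chi)=w^*(\ell)$. Since $w(\chi)<w^*(\chi)$, we have $i>0$ or $j>0$. Then $w^*(f)$ or $w^*(g)$ is at most $w^*(\ell)$. As $\alpha_k^*\to\infty$, this leaves finitely many rectangles.

Suppose now that all $\delta_k>0$, so that $\delta_{k-1}+\delta_{k+1}=b_k\delta_k$. We use a Newton polygon estimate familiar from \cite{LLZ}. Every monomial $f^ig^js^m$ of the $w^*$-leading form of $\ell$ has $i\delta_0+j\delta_1<0$. Let $p,q\ge0$ be the pole orders of this form in $f$ and $g$; they are not both zero. If $p>0$, the coefficient of $f^{-p}$ is divisible by $\bar\psi^p$. So there is a monomial with $i=-p$ and $j\ge cp-q$, which gives $p\delta_2<q\delta_1$. Likewise $q>0$ gives $q\delta_{-1}<p\delta_0$. Hence $p,q>0$ and $\delta_2/\delta_0<\delta_1/\delta_{-1}$.

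This holds in every chart, so $\delta_{k+2}/\delta_k$ is strictly decreasing. But $\delta_{k-2}+\delta_{k+2}=(bc-2)\delta_k$, and positivity gives $\delta_{2k}=C_1\lambda^k+C_2\lambda^{-k}$ with $\lambda>1$ and $C_1,C_2\ge0$. Such a sequence is log-convex, a contradiction.
\end{proof}

\begin{lemma}\label{dcc}Fix $\ell\in B\setminus0$. The minima of $w(\ell)$ on the edges and on the polygons of $\cC$ form a well-ordered set.
\end{lemma}
\begin{proof}Fix $C\ge1$. We show that each minimum not exceeding $C$ has the form
\begin{equation}\label{minmax}
\min\Big\{\max_{n\in F}\langle n,\sigma\rangle:\ \sigma_i\ge0,\ \textstyle\sum\sigma_i=1,\ \sigma_1\le t_1,\ \sigma_2\le t_2\Big\},
\end{equation}
where $F\subset\N^3$ is finite and $t_1,t_2$ are nonnegative fractions with numerator at most $10C$. This is enough. Indeed, any infinite sequence of such data has a subsequence on which $t_1,t_2$ do not increase. By the lemmas of Dickson and Higman \cite{Hig}, it contains a set $F$ each of whose points is dominated by a point of one later set $F'$. So the values cannot decrease strictly.

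For an edge, use the exponents of $Y_1,Y_2$ in (\ref{cox}), with $t_1=0$ and $t_2=1$.

For a polygon, take a rectangle containing a minimizer. Formulas (\ref{bary}) and (\ref{max}) give (\ref{minmax}) with $t_1=d/(be)$ and $t_2=e/(cd)$. By convexity, $t_2$ can be replaced by $1$ if $\beta<\beta^*=e/c$ at the minimizer. It can also be replaced by $1$ if no $\chi$ occurring in $\ell$ has $i<0$, since (\ref{max}) then remains valid in the adjacent rectangle across $\beta=\beta^*$. The symmetric statements hold for $t_1$. If all $\chi$ have $i,j\ge0$, the minimum is at $\alpha=\beta=0$ and both bounds can be replaced. If some $\chi$ has $i<0$, then $m\ge e$ and
$$e\sigma_3\le w(\chi)\le C.$$
Similarly $d\sigma_3\le C$ if some $\chi$ has $j<0$.

If the centre is a minimizer, we use a lowest chart and conclude by (\ref{tenth}). Otherwise we only have to treat a minimizer with $\beta=\beta^*$ and $\alpha<\alpha^*=d/b$. Choose it with $\alpha$ maximal. Of the two rectangles containing it, choose one with $2e\le cd$. By maximality some $\chi$ occurring in $\ell$ has $i>0$, so $\alpha\le C$. Then $e\sigma_3\ge e/2-C$. Hence $e\le4C$ whenever the bound $t_2$ is needed.
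\end{proof}

\begin{lemma}\label{low}Let $w\in\Pi$ be positive, and let $r\in B$ satisfy $w(r)\le1$. In a suitable chart $(f,g,s)$ of the sequence, either $r\in\C s+\C[f,g]$, or $d=2$ and $r\in\C s+\C g+\C g'+\C[f]$.
\end{lemma}
\begin{proof}We first work at the centre, in a lowest chart with $d<e$. Let $\chi=(-i,-j,m)\in\Sigma$ with $i,j\ge1$. From $m\ge\max(ie,jd)$ and $e/c\le d/2$ we get
$$2w^*(\chi)\ge|ie-jd|+i(e-2d/b).$$
Here $e-2d/b\ge1$, since $e>d$, and $e>2d$ if $b=1$. Also $ie\ne jd$ if $i=1$. So $w^*(\chi)\ge1$.

Equality would require $2e=cd$ and $e-2d/b=1$, that is, $d=2$, $c=e$ and $b(e-1)=4$. Then $\bar\psi=(s-\lambda g)^e$, and the chart $(f,g,s-\lambda g)$ has the same $d,e,b$ and a smaller $c$. By (\ref{rec}) its sequence has $d_{-1}\le e-2$ and $d_{-2}\le b(e-2)-2\le1$, which is impossible. Hence $w^*(\chi)>1$. Moreover $w^*(f'),w^*(g')\ge1$. So every element with $w^*\le1$ is a linear combination of $s,f',g'$ and monomials $f^ig^j$ of the lowest chart. These elements have no Laurent monomial in common.

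Now expand $r$ in the basis of a rectangle containing $w$. A basis element with $i,j<0$ that occurs has $w^*\le w\le1$, so the previous paragraph applies to it. It follows that $r$ is a linear combination of $s$ and of monomials $f_k^if_{k+1}^j$, each with $w\le1$. These involve only variables with $\alpha_k\le1$.

Suppose, after renumbering, that $\alpha_0\le1$ and $\alpha_k\le1$ with $k>0$. By (\ref{trop}), $\alpha_{n-2}+\alpha_{n+2}\ge3\alpha_n$ for all $n$, and $\alpha_2\ge1\ge\alpha_0$. So $\alpha_4,\alpha_6,\ldots\ge2$. If $k\ge3$ were odd, the same argument read backwards from $k$ would give $\alpha_1\ge\alpha_3$. Then $2\alpha_1\ge b_2\alpha_2$ and $2\alpha_2\ge b_1\alpha_1$, contrary to $bc\ge5$. Thus $k\le2$. If $k=2$, then $d_1=2$ and $\alpha_0=\alpha_2=1$. This gives the two alternatives.
\end{proof}

\begin{lemma}\label{cone}Let $w\in\Pi$ be positive and rational. Then $R=\gr_wB$ is normal and finitely generated, its class group is torsion, and $\bar\omega$ has no zero or pole in codimension one. Write $R=R(S,H)$ and $\Delta=\sum(1-1/m_\Gamma)\Gamma$. Locally analytically, $(S,\Delta)$ is a quotient of $\C^2$ by a finite abelian group, together with its branch divisor.
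\end{lemma}
\begin{proof}Perturbing $w$ into the interior of its rectangle degenerates $R$ to $\C[\Sigma]$. So $R$ is normal and finite over $\C[\bar f,\bar g,\bar u]$. By (\ref{locchart}), the open set $\bar f\ne0$ is the hypersurface $gg'=\bar\varphi(f,s)$, where $\bar\varphi$ is $s^d$ or a power of an irreducible binomial. The same holds for $\bar g\ne0$. These two sets cover $\Spec R$ up to codimension two, which gives the assertion on $\bar\omega$. The zero sets of $\bar f$ and $\bar g$ are irreducible and $R[1/\bar f\bar g]$ is factorial, so the class group is torsion.

Locally $(S,\Delta)$ is the quotient of a slice $\bar f=1$, $\bar g=1$ or $\bar u=1$ by a cyclic stabilizer. The first slice is smooth or locally of the form $gg'=s_1^k$, with the stabilizer acting diagonally. The second is similar. Finally, $\Spec\C[\Sigma]$ is smooth along $f=g=0$, $u=1$, since $\gcd(d,e)=1$. In the degeneration this locus is finite over the base. Hence $\Spec R$ is also smooth along it.
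\end{proof}

\section{A descent criterion}\label{sec:descent}

Fix a coordinate $\ell$ of $B$ and a partial derivative $E$ that kills it. In this section $w$ is either a point of an edge of $\cC$ that satisfies (b) for this $E$, or

\mni (c) a positive rational point of a polygon, scaled to have value group $\Z$.

\mni Put $N=w(\omega)$ and $R=\gr_wB$. In case (c) put $R^\natural=R$. In both cases $R^\natural=R(S,H)$, and we set $\Delta=\sum(1-1/m_\Gamma)\Gamma$.

The class group of $R^\natural$ is torsion, and $\bar\omega$ has no zero or pole in codimension one. In case (c) this is Lemma \ref{cone}. In case (b), $R^\natural_K=R_K$ is given by (\ref{cox}), and over each $f=a$ there is a single prime divisor. It comes from $R'$, so Lemma \ref{cyl} applies to it. By (\ref{vgamma}) we conclude that $K_S+\Delta\sim_\Q-NH$, and that $v_\Gamma(\bar\omega)$ is the log discrepancy of $\Gamma$ for $(S,\Delta)$.

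\begin{theorem}\label{descent}There are $s'\in B$ with $w(s')=N$ and a homogeneous divisorial valuation $v$ of $\Frac R$ such that:

i) $v(\bar s')=v(\bar\omega)$ and $Nv(\bar\ell)>w(\ell)v(\bar\omega)$;

ii) $v(r)\le C\deg r$ for a constant $C$ and all nonzero homogeneous $r\in R$;

iii) $s'$ lies in no kernel;

iv) in case (b), $v(f)<0$; if moreover $w$ is the midpoint of an edge with $d=2$, the quadratic form $\bar s'\in K[Y_1,Y_2]$ splits over $K$.
\end{theorem}
\begin{proof}{\it Step 1: a pencil.} The kernel of $\bar E$ in $R$ has transcendence degree two, and its degree zero part is $\C$. So it contains a pencil of homogeneous elements that includes a power of $\bar\ell$. A general member has a component not contained in $\bar\ell=0$. A multiple of this component is principal in $\Spec R^\natural$, and its equation is a unit of $R'$. Taking powers, we get $\ell_1,\ell_2\in R^\natural$ of the same degree $n>0$, killed by $\bar E$ and with no common component, where $\ell_1$ is a power of $\bar\ell$. Let $\cM$ be the pencil they span on $S$.

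For a divisorial valuation of $\C(S)$, choose a homogeneous extension $v$ and put
$$\vartheta=\max(\vartheta_1,\vartheta_2),\qquad\vartheta_i=v(\bar\omega)-\tfrac Nnv(\ell_i).$$
These numbers do not depend on the extension. By Lemma \ref{cyl}, $\vartheta<0$ at the restriction of $v_E$.

\mni {\it Step 2: a divisor $\Gamma$.} We construct a projective surface $S'$, obtained by extracting or adding one curve $\Gamma$, such that $\vartheta(\Gamma)<0$, the pair $(S',\Gamma+\Delta)$ is toric near $\Gamma$, and $-(K_{S'}+\Gamma+\Delta)$ is nef and big.

In case (c), $\vartheta$ is the log discrepancy for $(S,\Delta+\frac Nn\cM)$. So the log canonical threshold $\lambda$ of $\cM$ is less than $N/n$. Apply Theorem \ref{bir} $ii)$ to $\lambda$ times an average of general members. The resulting $\Gamma$ has $\vartheta(\Gamma)<0$. On the abelian cover of Lemma \ref{cone} it gives an invariant weighted blow-up. The group acts diagonalizably on the associated graded ring, so the coordinates of the blow-up can be taken to be eigenfunctions. Hence the pair is toric near $\Gamma$. The divisor $-(K_{S'}+\Gamma+\Delta)$ is the sum of $\lambda$ times the strict transform of $\cM$ and the pull-back of an ample divisor. It is therefore nef and big.

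In case (b), consider the divisorial valuations with $v(f)=-1$. They are induced by the discs of rational radius in the generic fibre $\PP^1_K$, taken over the field of Puiseux series in $1/f$. These discs are the rational points of a tree. The divisor $\Delta+\frac Nn\dv\ell_i$ cuts on the generic fibre a divisor $\sum m_j[z_j]$ of degree two. At the disc $\ord(\zeta-z)\ge t$ we have
$$\vartheta_i=\text{const}+t-\sum_{z_j\ne\infty} m_j\min(t,\ord(z-z_j)).$$
So the slope of $\vartheta_i$ in any direction is one minus the mass lying in that direction, and $\vartheta$ is convex. It tends to $+\infty$ at every end, because $\ell_1,\ell_2$ have no common zero on the generic fibre and the coefficients of $\Delta$ are less than one. Its minimum is negative, since $v_E(f)<0$.

By convexity the minimum is attained at a Galois invariant disc. Averaging the conjugates of a centre and truncating, we find a centre in $K$. The horizontal part of $\Delta$ lies in $Y_1Y_2=0$. If it has two components, their total mass is at least one. Then $\vartheta$ does not decrease on leaving the line that joins them, and we take the disc on this line. In all cases the valuation $\Gamma$ of the disc is monomial in $f$ and a coordinate $\zeta$ of $\PP^1_K$, with the horizontal part of $\Delta$ contained in $\{\zeta=0,\infty\}$. Add $\Gamma$ to $S$ as the fibre over $f=\infty$. The pair is toric near $\Gamma$, and
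$$-(K_{S'}+\Gamma+\Delta)\equiv\tfrac Nn\cM-\vartheta(\Gamma)\Gamma$$
is nef and big.

\mni {\it Step 3: a $2$-form.} By Theorem \ref{bir} $iii)$, the pair $(S,\Delta)$ is klt and there is a rational $2$-form $\eta$ with $\dv\eta=-\Delta^+$. It has the following properties:

\mni $(*)$ $\eta$ has at most simple poles on every model of $S'$, it has no zero on $S$, and it has poles along $\Gamma$ and along the components of $\Delta$.

\mni At the midpoint of an edge with $d=2$, we claim that $\eta$ can be chosen so that its horizontal poles are two sections. Suppose that they form an irreducible bisection $M$. The two points of $M$ on $\Gamma$ exhaust its different. By adjunction, $S$ is smooth along $M$, and $M$ meets no other component of $\Delta^+$ in $S$. The fibres of $S$ are irreducible and meet $M$. Hence $\Delta=0$ and $K_S$ is Cartier, so $S$ has Du Val singularities. Each singular fibre is then double, and carries two $A_1$ points, one $A_3$ point or one $D_k$ point \cite[\S3]{KeM}.

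There is at most one double fibre, say over $0$. Otherwise two distinct polynomials $f-a\in K_1[\xi]$ would be constant multiples of squares. Next, $\Spec K_1[\xi]$ spreads out to an open cylinder $U\times\AA^1\subset S$ on which $\ell_1\ell_2\ne0$. Its lines are closed in $S$, since $f$ is nonconstant on them. A general member of $\cM$ is a union of such lines, so $\cM$ has no base point in $S$. Thus $S$ is covered by the affine surfaces $\ell_i\ne0$, and each contains a cylinder. By \cite{Miy81} its singularities are cyclic quotients, which excludes $D_k$ for $k\ge4$.

A fibre with two $A_1$ points is a rational disc. A fibre with an $A_3$ point is obtained from such a fibre by blowing up one smooth point. Let $\Gamma_0$ be this rational disc over $0$, or the fibre itself if it is smooth. Over $\C^*$ the surface $S$ is $\C^*\times\PP^1$. The Birkhoff decomposition of $GL_2(\C[f^{\pm1}])$ gives a trivialization, with coordinate $\zeta$, in which both $\Gamma_0$ and $\Gamma$ are monomial. The form $\dlog f\wedge\dlog\zeta$ satisfies $(*)$, which proves the claim.

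\mni {\it Step 4: conclusion.} Define $\bar s'$, homogeneous of degree $N$, by $\bar\omega=\bar s'\,\eta\wedge\dlog\tau$. For a homogeneous extension $v$ of a divisorial valuation $\ord_G$ we have
$$v(\bar s')=v(\bar\omega)-(1+\ord_G\eta).$$
By $(*)$, $v_G(\bar s')\ge0$ for all curves $G\subset S$, so $\bar s'\in R^\natural$. Since $(S,\Delta)$ is klt, Theorem \ref{lift} $i)$ gives $\bar s'\in R$ in case (b) as well. Let $s'\in B$ have this leading form, and let $v$ be a homogeneous extension of $\ord_\Gamma$ with $v(\tau)\in\Q$.

Assertion $i)$ follows from $\ord_\Gamma\eta=-1$ and $\vartheta(\Gamma)<0$. For $ii)$, write $r=a\tau^k$ and intersect $\dv a$ with an ample divisor on $S'$. If a nonzero locally nilpotent derivation $E_1$ killed $s'$, Lemma \ref{cyl} would give $v_{E_1}(\bar\omega/\bar s')=-1$, contrary to $(*)$. This is $iii)$. Finally $iv)$ holds by Steps 2 and 3.
\end{proof}

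\section{Reduction to a partial derivative}\label{sec:main}

Everything is now in place for the main theorem.

\begin{theorem}\label{main}Let $D$ be a nonzero locally nilpotent derivation of $\C[x,y,z]$. There are a coordinate system $x',y',z'$ and kernels
$$A_0=\C[x',y'],\quad A_1,\quad\dots,\quad A_n=\ker D,$$
each obtained from the previous one by a local slice construction. If $A_n=\C[f,g]$, then $D=a\jac(f,g,\cdot)$ with $a\in A_n$.
\end{theorem}
\begin{proof}Suppose first that $\ker D$ contains a coordinate $f=x'$, and complete it to $x',y',z'$. By Rentschler's theorem, $(\ker D)_K$ is generated by a coordinate of $K[y',z']$. By the Jung--van der Kulk theorem there are $g_0=y',g_1,\dots,g_n$ with $K[g_i,g_{i+1}]=K[y',z']$ and $K[g_n]=(\ker D)_K$. Each $A_i=B\cap K[g_i]$ is a kernel. By Lemma \ref{rent} we may assume that $A_i=\C[f,g_i]$. The element $s=g_ig_{i+1}+1$ defines a local slice construction from $A_i$ to $A_{i+1}$. This case goes back to \cite{Fre97}.

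\medskip In general, let $\cC$ be the set of kernels that can be joined to $\ker D$ by a sequence of edges. By Lemma \ref{reverse}, an edge is a local slice construction in both directions. So it suffices to show that some member of $\cC$ contains a coordinate. Assume the contrary. Then Sections \ref{sec:charts} and \ref{sec:descent} apply to $\cC$, and by Theorems \ref{plinth} and \ref{known} $iv)$ each member of $\cC$ is the end of an edge.

Take $\ell=x$ and $E=\partial_z$. By Lemmas \ref{attain} and \ref{dcc}, some rational point $w$ minimizes $w(\ell)$ over all edges and polygons of $\cC$. We have $w(\ell)>0$, since $\ell$ lies in no member of $\cC$. In each of three cases we find a smaller value.

\mni -- {\it $w$ is the end of an edge.} Then $w=\deg_{D_A}$ with $A\in\cC$. Theorem \ref{plinth} $ii)$ gives an edge starting at $w$ on which $w_\beta(\ell)=k(d-\beta)$ for small $\beta$. This contradicts minimality.

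\mni -- {\it $w$ is interior to an edge and $\bar E(f)=0$.} Then $\bar E$ is a $K$-derivation of the ring (\ref{cox}). The extension $K[Y_1,Y_2]$ is finite and unramified in codimension one. So $\bar E$ lifts to it, and the lift is locally nilpotent \cite{Vas}. Its kernel is $K[Y]$ for a coordinate $Y$, which we may take homogeneous and semi-invariant under the covering group.

A coordinate has a nonzero linear term. Exchanging the ends of the edge if necessary, we therefore have $Y=Y_2+\lambda Y_1^{dq-1}$ with $\lambda\in K$ and $q\ge1$. Put $s_1=s+\lambda g^q$, so that $\bar s_1=Y_1Y$. After clearing denominators in $f$, $(f,g,s_1)$ is an edge through $w$. Since $\bar\ell\in K[Y]$, we have $\bar\ell=a(f)(\bar s_1^d/\bar g)^k$ with $k\ge1$. Increasing $\beta$ on the new edge decreases $w(\ell)$, a contradiction.

\mni -- {\it $w$ is as in (b) or (c).} Scale $w$, and take $s'$ and $v$ from Theorem \ref{descent}. We first show that $s'$ belongs to a chart.

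In case (b) we may assume $w(g)\le w(g')$. The basis of $B_K$ shows that either $s'\in Ks+K[g]$, or $w$ is the midpoint, $d=2$ and
$$s'=\lambda s+\mu g+\nu g'+a(f)$$
with $\lambda,\mu,\nu,a\in K$ and $\nu\ne0$. In case (c), Lemma \ref{low} gives the same alternative in a suitable chart, with $\C s+\C[f,g]$ in place of $Ks+K[g]$ and with $\lambda,\mu,\nu\in\C$.

The second possibility reduces to the first. Complete the square, and rescale $g'$ in case (b), so that $\varphi=s^2-a_0(f)$. The form $\mu Y_1^2+\lambda Y_1Y_2+\nu Y_2^2$ has a factor $Y_2+\kappa Y_1$. Here $\kappa\in\C$ in case (c), and $\kappa\in K$ in case (b) by Theorem \ref{descent} $iv)$. Put $s_1=s+\kappa g$ and $g_1=\varphi(f,s_1)/g=g'+2\kappa s+\kappa^2g$. Then $s'=\lambda_1s_1+\nu g_1+a(f)$. In case (c) the triple $(f,g_1,s_1)$ is a chart. In case (b) it is an edge of $\cC$, up to factors in $K$.

We thus have a kernel $\C[f,g]\in\cC$ with $\jac(f,g,s')=P_1(f)g$. By Theorem \ref{descent} $iii)$, $P_1\ne0$, and in case (c) $P_1\in\C^*f$. Now
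$$\omega=\frac{fs'}{P_1(f)}\,\dlog f\wedge\dlog g\wedge\dlog s'.$$
Since $w(\omega)=w(s')$, (\ref{toric}) shows that $w$ is monomial in $f,g,s'$. So the same formula holds for the leading forms. In case (b), (\ref{toric}) and $v(\bar\omega)=v(\bar s')$ give $v(f/P_1)\le0$. As $v(f)<0$, we get $\deg P_1\le1$. By Theorem \ref{known} $iv)$, applied to $g$, $P_1$ is not constant. After translating $f$, the triple $(f,g,s')$ is a chart in both cases. By (\ref{toric}), $v$ is monomial in $\bar f,\bar g,\bar s'$.

Let $w_\varepsilon$ be the monomial degree function in this chart whose weights are those of $w$ minus $\varepsilon$ times those of $v$. For small $\varepsilon>0$, Theorem \ref{descent} $ii)$ gives $w_\varepsilon(r)\ge w(r)-\varepsilon v(\bar r)\ge0$ for all $r\in B\setminus0$. By Theorem \ref{descent} $i)$,
$$\frac{w_\varepsilon(\ell)}{w_\varepsilon(s')}=\frac{w(\ell)-\varepsilon v(\bar\ell)}{N-\varepsilon v(\bar\omega)}<\frac{w(\ell)}N.$$
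By Lemma \ref{attain}, the minimum on the polygon of $(f,g,s')$ is smaller than the one we started from. This contradiction completes the proof.
\end{proof}

\begin{corollary}The automorphism group of $\C[x,y,z]$ acts transitively on the connected components of the graph whose vertices are the kernels, two of them being joined when they are related by a local slice construction.
\end{corollary}

\section{Examples}

Both examples use $F=xz-y^2$. The kernel $\C[F,x]$ has $\jac(F,x,y)=x$.

\begin{example}Every nonzero polynomial $P$ occurs in the second case of Theorem \ref{plinth} $i)$. Put $s=P(F)y+x^3$. Then $(F,x,s)$ is an edge, and
$$s^2+FP(F)^2=xG,\qquad G=P(F)^2z+2P(F)x^2y+x^5.$$
No $F-a$ divides $G$. By Lemma \ref{reverse}, $\C[F,G]$ is a kernel and $\jac(F,G,s)=-P(F)G$. Modulo $G$, the element $s$ has degree two over $\C(F)$. Modulo $F-a$, for a root $a$ of $P$, we have $s=x^3$ and $G=x^5$, so $s$ has degree five over $\C(G)$. Thus $s$ is not congruent to an element of the kernel modulo any prime factor of $P(F)G$. Hence $P(F)G$ generates the plinth ideal.
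\end{example}

\begin{example}For $P(F)=F$ we recover the rank three derivation of \cite{Fre98}. Its plinth generator is $FG$, and its two relations are $\varphi=s^2+F^3$ and $\psi=s^5-G^3$. So $(d,e)=(2,5)$ and $b=c=3$. In one direction the recurrence (\ref{rec}) gives the Fibonacci degrees $2,5,13,34,\dots$ of \cite{Fre97}. In the other it gives $cd-e=1$, which corresponds to the kernel $\C[F,x]$ containing a coordinate. One more local slice construction, using $Fy+1$ and keeping $x$ fixed, leads to $\C[x,y]$.
\end{example}

\end{document}
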